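# Smooth separation and reattachment for the steady Prandtl equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the steady Prandtl equations with prescribed wall shear and unknown pressure are locally well posed across separation. The shear may change sign in an arbitrary way, and the solution is $C^\infty$. As a consequence we construct smooth boundary layers, under a strictly adverse pressure gradient, that start attached, separate, enclose a recirculating bubble and reattach. We also show that every smooth function on a compact interval is the wall shear of a smooth boundary layer.

## 1. Introduction

The steady Prandtl system in $y>0$ is
$$uu_x+vu_y-u_{yy}=-p_x,\qquad u_x+v_y=0,\qquad u=v=0\ \text{ at }y=0,\tag{1.1}$$
with $u\to u_E(x)>0$ as $y\to\infty$ and $p_x=-u_E\,\partial_xu_E$. The wall shear is $\tau(x)=u_y(x,0)$. Separation occurs where $\tau$ reaches zero. We address the classical question of whether a solution can pass through such a point into reversed flow.

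### Previous results

Rigorous results treat the two sides of separation separately.

*Up to separation.* Oleinik solved (1.1) for attached flow with given pressure [OS]. Goldstein [G] predicted a singularity $\tau\sim\sqrt{x_*-x}$ beyond which the solution cannot be continued. Dalibard and Masmoudi [DM] proved this law for a class of data, and Shen, Wang and Zhang [SWZ] proved separation for a broader class. Most recently, Duong, Ghoul, Iyer and Maekawa [DGIM] proved that the square-root law is stable and constructed the rates $(x_*-x)^{k/2}$ for all integers $k\ge1$. These solutions are constructed only up to $x_*$.

*Beyond separation.* Iyer and Masmoudi [IM1, IM2] constructed perturbations of the reversed Falkner–Skan flows. Dalibard, Marbach and Rax [DMR] solved (1.1) near an interior curve $\{u=0\}$. In these works the reversal curve stays away from the wall, so there is no separation point.

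*Across separation.* Catherall and Mangler [CM] found numerically in 1966 that the singularity disappears when the pressure is treated as an unknown. They prescribed the displacement thickness. Klineberg and Steger [KS] prescribed the wall shear and computed regular separated flows; see also Carter [C]. To my knowledge, no well-posedness theorem across separation has been proved, and no solution of (1.1) passing from $\tau>0$ to $\tau<0$ has been rigorously constructed.

### Results

Put $r=1/u_E$ and write the stream function as $\psi(x,y)=\Psi(x,u_E(x)y)$. We call the second argument of $\Psi$ again $y$, denote its derivative by a prime, and set
$$[U,\phi]=U\phi'-U'\phi .$$
Then (1.1), with wall shear $\tau$, becomes
$$r[\Psi',\Psi_x]+r_x(1-\Psi'^2)-\Psi'''=0,\qquad(\Psi,\Psi',\Psi'')|_{y=0}=(0,0,r^2\tau).\tag{1.2}$$
Let $\mathcal H^k=\{f:e^yf\in H^k(0,\infty)\}$. A *smooth layer* on an interval $I$ is a solution with $0<r\in C^\infty(I)$ and $1-\Psi'\in C^\infty(I;\mathcal H^k)$ for every $k$.

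Fix a smooth layer $(\bar\Psi,\bar r)$ on a compact interval $J$, with wall shear $\bar\tau$, such that
$$\bar\Psi'(x,y)\ge c_*\min(y^2,1),\qquad c_*>0.\tag{1.3}$$
This allows $\bar\tau$ to vanish. Fix $x_0<x_1$ in the interior of $J$ and let $I=J\cap(-\infty,x_1]$. A smooth layer on $I$ is *$\delta$-close* if it equals $(\bar\Psi,\bar r)$ for $x\le x_0$ and
$$\|r-\bar r\|_{C^n(I)}+\|\Psi'-\bar\Psi'\|_{C^n(I;\mathcal H^3)}\le\delta .$$
Here $n$ is an absolute integer, fixed in Section 4.

**Theorem 1 (well-posedness across separation).** There are $\varepsilon,C>0$ with the following properties.

(a) Let $\tau\in C^\infty(I)$ equal $\bar\tau$ for $x\le x_0$, and suppose $\delta:=C\|\tau-\bar\tau\|_{C^{n+3}(I)}\le\varepsilon$. Then there is a $\delta$-close smooth layer with wall shear $\tau$. On $y>0$, the function $u(x,\cdot)$ is positive if $\tau(x)\ge0$ and changes sign exactly once if $\tau(x)<0$.

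(b) If two smooth layers are $\varepsilon$-close and $\tau_1\ge0$ near $x_1$, then
$$\|r_1-r_2\|_{L^2(I)}+\|\Psi_1'-\Psi_2'\|_{L^2(I;\mathcal H^2)}\le C\|\tau_1-\tau_2\|_{H^1(I)}.$$
In particular, the layer in (a) is locally unique if $\tau\ge0$ near $x_1$.

The constants depend only on $J,x_0,x_1,c_*,\min\bar r$ and bounds for finitely many norms of $\bar r$ and $1-\bar\Psi'$.

Part (a) places no condition on the zeros of $\tau$ and requires no orthogonality conditions.

**Theorem 2 (a separation bubble).** There is a smooth layer on $0<x\le4$, with $p_x>0$, such that:

1. it is an attached Falkner–Skan flow for $x\le1$;
2. $\tau>0$ on $(0,2)\cup(3,4]$, $\tau<0$ on $(2,3)$, and both zeros are simple;
3. $\{\psi<0\}=\{2<x<3,\ 0<y<\Gamma(x)\}$, where the smooth streamline $y=\Gamma(x)$ meets the wall transversally at $x=2$ and $x=3$ and encloses closed streamlines.

**Theorem 3 (every wall shear occurs).** Every $C^\infty$ function on a compact interval is the wall shear of a smooth layer with $p_x>0$.

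The pressure is an output in these theorems, so they are consistent with the stability of Goldstein's singularity at fixed pressure. The reversed flow we construct is weak relative to $u_E$. We make no claim about the Navier–Stokes limit.

### Method

The starting point is [IM1]. There the nonlocal term $vu_y$ is removed by the von Mises unknown $[U,\phi]$ where $U\ne0$, and by the Crocco–Masmoudi–Wong unknown $\phi''-U''\phi'/U'$ where $U'\ne0$ (see [MW]). A Fourier transform in $x$ then reveals an elliptic Dirichlet-to-Neumann relation inside the forward–backward problem.

At a separation point $U$ and $U'$ vanish together, and the local profile is $U=ay+y^2/2$. We show that the relation between wall shear and pressure is elliptic for every $a\in\mathbb R$. The main tool is a combination of the two unknowns of [IM1] whose singularities cancel (Section 2). Section 3 derives a resolvent estimate that is uniform as the reversal curve meets the wall. Sections 4–6 prove the theorems.

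## 2. The model problem at separation

In this section $U=ay+y^2/2$ and $Y>2|a|$. Let $\phi$ solve
$$\phi'''=\lambda([U,\phi]+1),\qquad\phi(0)=\phi'(0)=\phi''(0)=0,\tag{2.1}$$
and put $b(y;\lambda)=[U,\phi]+1$. This is the linearized flow with pressure perturbation $e^{\lambda x}$ and no perturbation of the wall shear. We show that it cannot decay in $y$.

**Proposition 4.** We have $|b(Y;\lambda)|\ge1$ if $\operatorname{Re}\lambda=0$, and also if $\operatorname{Re}\lambda\ge0$ and $a\ge0$.

We will prove that $b(Y;\cdot)$ has only real zeros. By continuity we may assume $a\neq0$. Consider
$$c'''=\lambda[U,c].\tag{2.2}$$
Let $\Phi$ and $\Xi$ be the solutions with $(c,c',c'')(0)=(0,0,1)$ and $(0,1,0)$. The function $U$ is also a solution, and $U=\Phi+a\Xi$.

**Lemma 5.** Let $\lambda\ne0$ and $A$ be real. If $c=\Phi-AU$ satisfies $c(Y)=c'(Y)=0$, then $\lambda a(1-A)\le0$.

*Proof.* For a real solution of (2.2) define
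$$E=c''^2-\lambda Uc'^2+2\lambda U'cc'-\lambda c^2,\qquad F=2cc''-c'^2-\lambda Uc^2 .$$
Differentiation gives
$$E'=\lambda U'c'^2,\qquad F'=-3\lambda U'c^2.\tag{2.3}$$
Let $y_0=\max(0,-2a)$ be the largest zero of $U$.

**The case $\lambda<0$.** We have $E[\Xi](0)=0$. If $a<0$, then $\Xi''''=|\lambda|(|U|\Xi''+\Xi)$ on $[0,y_0]$ and $\Xi'''(0)=0$, so $\Xi$ and $\Xi'$ are positive and increasing on $(0,y_0]$. Since $U'$ is odd about $y_0/2$, (2.3) gives $E[\Xi](y_0)\le0$.

For either sign of $a$, it follows that $E[\Xi]<0$ on $(y_0,\infty)$. A zero of $\Xi$ there would give $E[\Xi]\ge0$. Hence $\Xi(Y)>0$, and the claim follows from $(1-A)U(Y)=a\Xi(Y)$.

**The case $\lambda>0$.** On $[y_0,Y]$ we have $U,U'\ge0$. So $(c,-c',c'')$ solves a linear system with nonnegative coefficients in the variable $Y-y$. Thus
$$c,\ -c',\ c''\ \text{ have the strict sign of }c''(Y)\text{ on }[y_0,Y).\tag{2.4}$$
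As $c(0)=0$, this forces $a<0$. By scaling, take $a=-1$. For the rest of the proof, **the independent variable is $z=y-1$**. Then $U=(z^2-1)/2$, the wall is $z=-1$, and the endpoint is $Z=Y-1>1$. We assume $A\ge1$ and derive a contradiction.

*Step 1: signs.* At a zero of any solution, $F\le0$. By (2.3), $F[\Phi]>0$ on $(-1,0]$ and $F[c]>0$ on $[0,Z)$. Write
$$(P,Q,W)=(c,c',c'')(0),\qquad(c_0,c_1,c_2)=(c,-c',c'')(1).$$
Then $\Phi(0)>0$, so $P>A/2$ and $c>0$ on $[0,Z)$. Consequently $c''(Z)>0$. By (2.4) and $F[c](1)>0$,
$$c_0,c_1,c_2>0,\qquad c_1^2\le2c_0c_2.\tag{2.5}$$

*Step 2: a global good unknown.* Put $q=[U,c]$ and
$$\chi=\Big(c''-\frac{c'}z\Big)-\frac{2q}z=c''-zc'+2c,\qquad j=2c-zc'+\frac2\lambda c''.$$
Equation (2.2) gives
$$\chi'=\lambda q-zc''+c',\qquad\chi''=\lambda U\chi,\qquad q'-zq=U\chi,\qquad j'=-z\chi.\tag{2.6}$$

Since $c''(-1)=1-A\le0<c''(1)$, the function $q=c'''/\lambda$ is positive somewhere in $(-1,1)$. As $q(-1)=0$ and $U<0$ on $(-1,1)$, the third identity shows that $\chi$ is negative somewhere in this interval. Also $\chi(-1)=\chi'(-1)=1$ and $\chi(1)>0>\chi'(1)$. Thus $\chi$ has two positive local maxima in $(-1,1)$ with a negative value between them.

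Write $\chi=\varrho\cos\vartheta$ and $\chi'=-k\varrho\sin\vartheta$, with $k=\sqrt{\lambda/2}$. Since $0\le-\lambda U\le k^2$, we have $0\le\vartheta'\le k$. The angle increases by at least $2\pi$ between the maxima. Therefore
$$\lambda\ge2\pi^2>18.$$

*Step 3: the interval $[0,1]$.* Set
$$S_1^2=\tfrac2\lambda\chi'(1)^2,\qquad S_2^2=2\int_0^1z\chi^2\,dz,\qquad S^2=\chi(0)^2+\tfrac2\lambda\chi'(0)^2,$$
with $S_1,S_2\ge0$. Integrating $(\chi'^2-\lambda U\chi^2)'=-\lambda z\chi^2$ gives $S^2=S_1^2+S_2^2>0$.

Let $M=\lambda c_0+c_2$. Then $|\chi'(1)|=M+c_1\ge M$, and $c_1\le M/\sqrt{2\lambda}$ by (2.5). Hence
$$0<j(1)=\tfrac2\lambda M+c_1\le\big(\sqrt{2/\lambda}+\tfrac12\big)S_1\le\tfrac56S_1 .$$
Also $|j(0)-j(1)|=|\int_0^1z\chi\,dz|\le S_2/2$. By Cauchy–Schwarz,
$$j(0)^2\le\big(\tfrac{25}{36}+\tfrac14\big)S^2=\tfrac{17}{18}S^2.\tag{2.7}$$

*Step 4: the interval $[-1,0]$.* For every real $t$, $E[c+tU]$ is nonincreasing on this interval. For $t\ge P$ this gives
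$$(W+t)^2+\tfrac\lambda2Q^2-\lambda(P-t/2)^2\le(t+1-A)^2\le t^2 .$$
Taking $t=2P$ shows that $-4P\le W\le0$. We may therefore take $t=2P+4W/\lambda\ge P$, which gives
$$(W+2P)^2+\tfrac\lambda2Q^2\le4P^2-4W^2/\lambda .$$
The left side is at least $S^2$, because $\chi(0)=W+2P$ and $\chi'(0)=(1-\lambda/2)Q$. Finally,
$$j(0)^2=\Big(2P+\frac{2W}\lambda\Big)^2=\Big(1-\frac1\lambda\Big)\Big(4P^2-\frac{4W^2}\lambda\Big)+\frac4\lambda(P+W)^2>\frac{17}{18}S^2 .$$
This contradicts (2.7). ∎

*Proof of Proposition 4.* We return to the variable $y$. Put $G(\varphi)=a\varphi''(0)-\varphi'(0)$. If $\varphi,\omega\in H^3(0,Y)$ have double zeros at $Y$, integration by parts gives
$$\int_0^Y[U,\varphi]\,\omega'''=\varphi(0)G(\omega)-\int_0^Y(U\varphi''\omega''+\varphi'\omega').\tag{2.8}$$

For $f\in L^2(0,Y)$, let $\varphi_f$ solve $\varphi_f'''=f$ with $\varphi_f(0)=\varphi_f(Y)=\varphi_f'(Y)=0$. Set $Tf=[U,\varphi_f]$. The operator $T$ is compact, and it is self-adjoint by (2.8). It is injective, since $Tf=0$ makes the $C^1$ function $\varphi_f$ a multiple of $U$, while $U(Y)\ne0$.

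Choose a real orthonormal basis with $Tf_k=f_k/\lambda_k$, and put $\varphi_k=\varphi_{f_k}$. Then $\varphi_k$ solves (2.2) with $\lambda=\lambda_k$, so $\varphi_k=s_k(\Phi-A_kU)$ for real $s_k,A_k$. By Lemma 5,
$$m_k:=-\lambda_kG(\varphi_k)\varphi_k''(0)=-s_k^2\lambda_ka(1-A_k)\ge0 .$$

Now let $\lambda\notin\mathbb R$. Put $e=(1-y/Y)^2$, $f=\lambda(1-\lambda T)^{-1}[U,e]$ and $c=e+\varphi_f$. Then $c$ solves (2.2) and has a double zero at $Y$. Applying (2.8) in both orders gives $\int_0^Y[U,e]f_k=G(\varphi_k)$. Since $f\mapsto\varphi_f''(0)$ is continuous on $L^2$,
$$\frac{c''(0)}\lambda=\frac2{Y^2\lambda}+\sum_k\frac{m_k}{\lambda-\lambda_k}.$$
The right side has nonzero imaginary part, so $c''(0)\ne0$.

By (2.1), $b'''=\lambda(Ub'+2U'b)$ with $(b,b',b'')(0)=(1,0,0)$. Hence $cb''-c'b'+c''b-\lambda Ubc$ is constant, and $c''(Y)b(Y)=c''(0)$. Thus $b(Y;\cdot)$ has only real zeros.

Equation (2.1) also gives
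$$b(y)=1+\frac\lambda2\int_0^y(y-t)\big(a(y+t)+yt\big)b(t)\,dt .$$
Iterating, we see that $b(Y;\cdot)$ is entire and bounded by $\cosh(C|\lambda|^{1/2})$. Hadamard's theorem yields $b(Y;\lambda)=\prod_k(1-\lambda/\nu_k)$ with real $\nu_k$. For imaginary $\lambda$, every factor has modulus at least one. If $a>0$, the kernel is nonnegative, so all $\nu_k<0$, and the same holds for $\operatorname{Re}\lambda\ge0$. ∎

## 3. A uniform resolvent estimate

Let $H=\mathcal H^0$. Define Hilbert spaces of pairs $w=(\phi,\rho)$, where $\rho\in\mathbb C$, by
$$X_0=\{\phi'\in\mathcal H^1,\ \phi(0)=\phi'(0)=0\},\qquad X=\{\phi'\in\mathcal H^2,\ \phi(0)=\phi'(0)=\phi''(0)=0\}.$$
Their norms control $\|\phi\|_\infty$. Integration by parts gives $\|f\|_H\le\|f'\|_H$ on $\mathcal H^1$, so $\|w\|_X\asymp\|\phi'''\|_H+|\rho|$.

A pair of real functions $(U,h)$ is *$K$-admissible with parameter $a\in[-K,K]$* if
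$$\|U'\|_{\mathcal H^2}+\|h\|_{\mathcal H^2}\le K,\qquad h(0)=1,\qquad\frac1K\le\frac{(1+y)^2U(y)}{y(y+a)}\le K\quad(y>0,\ y\ne-a).$$
The sign of $a$ is that of $U'(0)$. Define $B:X_0\to H$ and $D:X\to H$ by
$$Bw=[U,\phi]+\rho h,\qquad Dw=\phi'''.$$
Put $\gamma=1/16$.

**Proposition 6.** There are $\Lambda,C$, depending only on $K$, such that the following holds. If $|\lambda|\ge\Lambda$, $\operatorname{Re}\lambda\ge0$ and $a\operatorname{Re}\lambda\ge-1$, then $\lambda B-D:X\to H$ is invertible, and
$$\|w\|_X+|\lambda|^\gamma\|w\|_{X_0}\le C\|(\lambda B-D)w\|_H .$$

*Proof.* Write $q=[U,\phi]$, $b=q+\rho h$ and $f=\lambda b-\phi'''$. Define the viscous length $\ell>0$ and the numbers $d,\sigma$ by
$$d=|a|+\ell,\qquad|\lambda|\ell^3d=1,\qquad\sigma=\ell/d\le1 .$$
Then $\ell\le|\lambda|^{-1/4}$. For $w\ne0$, normalize
$$N:=\|\phi'''\|_H+\|\lambda b\|_H=\ell^{-1/2},\qquad\text{so that}\qquad\|b\|_H\le\ell^{5/2}d.$$

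*Step 1: bounds that follow from the normalization.* Let $\Delta(y)$ be the distance to the zero set of $U$ in $[0,\infty)$, which has at most two points. Admissibility gives $|U|\asymp\min(1,\Delta(|a|+\Delta))$. For $1\le M\le1/\ell$ let $\Omega_M=\{\Delta\le M\ell\}$. We have $|U|\le C_M\ell d$ and $|U'|\le C_Md$ on $\Omega_M$, and $|U|\gtrsim\min(1,\Delta d)$ outside $\Omega_1$.

The wall conditions give $|\phi^{(k)}|\le C_M\ell^{2-k}$ on $[0,M\ell]$ for $k\le2$. Averaging $\rho h=b-q$ over $[0,\ell]$ then gives $|\rho|\le C\ell^2d$. Inserting $q=b-\rho h$ and using Cauchy–Schwarz, we obtain
$$\int_{\Omega_M^c}\frac{|q|}{U^2}\lesssim\frac{\|b\|_H}{(M\ell)^{3/2}d^2}+\frac{|\rho|}{M\ell d^2}+\ell^2d\lesssim\frac\sigma M,\tag{3.1}$$
$$\int_{\Omega_M^c}\frac{e^{2y}|q|^2}{U^2}\lesssim\frac{\|b\|_H^2}{(M\ell d)^2}+\frac{|\rho|^2}{M\ell d^2}+\ell^4d^2\lesssim\frac{\ell^3}M.\tag{3.2}$$

Let $A=\phi/U$, so that $A'=q/U^2$. We claim that
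$$|A|\le C\sigma\ \text{ off }\Omega_1,\qquad|\phi^{(k)}|\le C_M\ell^{2-k}\ \text{ on }\Omega_M\quad(k\le2).\tag{3.3}$$
If $a\ge-4\ell$, this follows from the bounds near the wall and (3.1).

If $a<-4\ell$, the same argument gives $|A|\le C\sigma$ on $[\ell,|a|-\ell]$. Hence $|\phi|\le C\ell^2$ on $[|a|-2\ell,|a|-\ell]$. Within distance $(M+2)\ell$ of $|a|$, the $k$th derivative of $\phi$ differs from that of its quadratic Taylor polynomial by at most $C_M\ell^{2-k}$. Equivalence of norms on quadratics gives the second bound in (3.3). In particular $|A(|a|+\ell)|\le C\sigma$, and (3.1) completes the first bound.

Since $\phi'=q/U+U'A$, (3.2) and (3.3) imply
$$\|\phi'\|_H\le C\ell^{3/2}+C\sup_{\Omega_1^c}|A|.\tag{3.4}$$
Thus $\|\phi'\|_H+|\rho|\le C\ell^{1/2}N$. Interpolation gives $\|w\|_{X_0}\le C\ell^{1/4}N\le C|\lambda|^{-\gamma}N$.

It remains to prove $N\le C\|f\|_H$. If this fails, there is a normalized sequence with $|\lambda|\to\infty$ and $\|f\|_H=o(\ell^{-1/2})$. We may assume that $\sigma$ and $\lambda/|\lambda|$ converge.

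*Step 2: for each fixed $M$, $\sup_{\Omega_M}|\phi|=o(\ell d)$.* If $\sigma\to0$, this follows from (3.3).

Otherwise $|a|=O(\ell)$. Along a subsequence,
$$a/\ell\to\hat a,\qquad\ell^4\lambda\to\hat\lambda\ne0,\qquad\ell^{-3}\rho\to\hat\rho .$$
Since $U''$ is uniformly Hölder continuous, we may also assume $\ell^{-2}U(\ell y)\to\hat U=\kappa y(y+\hat a)$ in $C^1_{\rm loc}$, with $\kappa>0$. Likewise $\ell^{-2}\phi(\ell y)\to\hat\phi$ in $C^2_{\rm loc}$, with $\hat\phi'''\in L^2(0,\infty)$. The limit satisfies
$$\hat\phi'''=\hat\lambda([\hat U,\hat\phi]+\hat\rho),\qquad\hat\phi(0)=\hat\phi'(0)=\hat\phi''(0)=0 .$$
If $\hat a<0$, then $\operatorname{Re}\lambda=O(1/\ell)$, so $\hat\lambda$ is imaginary. In all cases Proposition 4 gives $|\hat\phi'''(y)|\ge|\hat\lambda\hat\rho|$ for large $y$. Hence $\hat\rho=0$ and $\hat\phi=0$, which proves the assertion.

It follows that $A\to0$ uniformly on $\Omega_M\setminus\Omega_1$. As $M$ is arbitrary, (3.1) and (3.4) give $\sup_{\Omega_1^c}|A|\to0$ and $\|\phi'\|_H\to0$.

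*Step 3: the energy identity.* Multiplying the equation by $\bar b$ gives
$$\lambda\|b\|_{L^2}^2+\int\phi''\bar q'=\int f\bar b+\bar\rho\int\phi'h''=o(\ell^2d).$$
On $\Omega_M$ use $q'=U\phi''-U''\phi$. Outside $\Omega_M$ use $\phi''=q'/U+U''A$, and integrate the second term by parts. Then $\int\phi''\bar q'$ equals the real number
$$\mathcal D=\int_{\Omega_M}U|\phi''|^2+\int_{\Omega_M^c}\frac{|q'|^2}U$$
plus the remainder
$$-\int_{\Omega_M}U''\phi''\bar\phi+\big(U''A\bar q\big)\Big|_{\partial\Omega_M^c}-\int_{\Omega_M^c}U'''A\bar q-\int_{\Omega_M^c}\frac{U''|q|^2}{U^2}.$$
We have $|q|\le C_M\ell^2d$ on $\Omega_M$ and $\|q\|_H\le C\ell^2d$. By Step 2, the first three terms are $o(\ell^2d)$. By (3.2), the last has modulus at most $C\ell^2d/M$. Therefore
$$\big|\lambda\|b\|_{L^2}^2+\mathcal D\big|\le(C/M+o(1))\,\ell^2d .$$

If $\lim\lambda/|\lambda|\ne1$, take the imaginary part. If the limit is $1$, then $a\ge-2/|\lambda|=-o(\ell)$. In that case $U>0$ outside $\Omega_M$ and $\mathcal D\ge-o(\ell^3)$, and we take the real part. Letting $M\to\infty$, we obtain in both cases
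$$\|\lambda b\|_{L^2}=o(\ell^{-1/2}).$$

*Step 4: the weight.* On $y\ge K+1$ we have $U\asymp1$ and
$$\lambda b-(b'/U)'=f+(U''A-\rho h'/U)'.$$
The last term is $O(1)$ in the weighted $L^2$ norm on this half-line. Let $\theta$ be a cutoff supported there and equal to one for $y\ge K+2$. Multiply by $\theta^2e^{2y}\bar b$. Since $\operatorname{Re}\lambda\ge0$, taking moduli and using Young's inequality gives
$$|\lambda|\,\|\theta b\|_H^2\le C(\|f\|_H+1)\|b\|_H+C\|b\|_H^2 .$$
With Step 3, this yields $\|\lambda b\|_H=o(\ell^{-1/2})$. The equation gives the same bound for $\phi'''$, contradicting the normalization. This proves the estimate.

*Step 5: surjectivity.* The operator is a compact perturbation of $w\mapsto\lambda U(\infty)\phi'-\phi'''$. For large $|\lambda|$, the explicit Green function shows that $g\mapsto\lambda U(\infty)g-g''$ is an isomorphism from $\{g\in\mathcal H^2:g(0)=0\}$ onto $H$. The space $X$ has one more boundary condition and one more scalar unknown. So the index is zero, and injectivity implies surjectivity. ∎

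## 4. The linear problem with variable coefficients

We use a parametrix in the spirit of Kato and Tanabe [KT]. For a symbol $s(x,\xi)$ with values in bounded operators between Hilbert spaces, set
$$\operatorname{Op}(s)f(x)=\frac1{2\pi}\int e^{ix\xi}s(x,\xi)\hat f(\xi)\,d\xi,\qquad\widehat{\operatorname{Op}'(s)f}(\xi)=\int e^{-ix\xi}s(x,\xi)f(x)\,dx .$$

We need the Calderón–Vaillancourt theorem in its Hilbert-valued form ([CV]; [H, §18.6]). It provides an integer $n_0\ge1$ with the following property. If
$$\|\partial_x^j\partial_\xi^ks\|\le M|\mu+i\xi|^{(1-\gamma)j-k}\qquad(j,k\le n_0),\tag{4.1}$$
then both operators are bounded on $L^2$ with norm at most $CM$. The usual statement has $\mu=1$, and rescaling $x$ gives the same constant for all $\mu\ge1$. Fix $n=n_0+1$.

We abbreviate $H^s(\mathbb R;E)$ to $H^sE$. For a function with values in a Banach space, put $|g|_s=\|\langle\xi\rangle^s\hat g\|_{L^2}$. This is the $H^s$ norm in a Hilbert space. By Young's inequality, it is an algebra norm for bounded multilinear products when $s>1/2$.

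**Proposition 7.** For $x\in\mathbb R$, let $B(x)$ come from a $K$-admissible pair with parameter $a(x)$. Suppose that $\|B\|_{C^n}+\|G\|_{L^\infty}\le K$, where both functions take values in $\mathcal L(X_0,H)$. There is $\mu=\mu(K)\ge1$ such that, if $a(x)\ge-1/\mu$ for all $x$, the operator
$$L=B(\partial_x+\mu)-D+G$$
has the following properties.

(i) For each $f\in L^2H$ there is a unique $w\in L^2X$ with $Lw=f$. It satisfies $\|w\|_{L^2X}+\|w\|_{H^\gamma X_0}\le C\|f\|_{L^2H}$.

(ii) If $f=0$ for $x<x_*$, and $a\ge0$ on some interval $(x_*-\eta,x_*)$, then $w=0$ for $x<x_*$.

(iii) Let $s\ge2$. If $B=B_\infty+B_1$, with $B_\infty$ constant and $|B_1|_s+|G|_s\le K'$, then
$$\|w\|_{H^sX}+\|w\|_{H^{s+\gamma}X_0}\le C(K,K',s)\|f\|_{H^sH}.$$

*Proof.* (i) Put $L_0=L-G$, $\lambda=\mu+i\xi$ and $R=(\lambda B(x)-D)^{-1}$. We have
$$\lambda BR=1+DR,\qquad R_\xi=-iRBR,\qquad R_x=-\lambda RB_xR .$$
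Proposition 6 gives $\|BR\|\le C|\lambda|^{-1}$ and $\|(\partial_x^jB)R\|\le C|\lambda|^{-\gamma}$ in $\mathcal L(H)$. Repeated differentiation shows that $R:H\to X$ and $|\lambda|^\gamma R:H\to X_0$ satisfy (4.1) with $M=C(K)$.

On test functions, differentiation and integration by parts give
$$L_0\operatorname{Op}(R)=1-\operatorname{Op}\big((1+DR)B_xR\big),\qquad\operatorname{Op}'(R)L_0=1+\operatorname{Op}'(RB_xRD).\tag{4.2}$$
For the second identity we used $\partial_x(RB)=-RB_xRD$ on $X$. The two remainders have norm $O(\mu^{-\gamma})$ on $L^2H$ and $L^2X$, respectively.

For large $\mu$, the first identity gives a right inverse by a Neumann series. The second, used also after multiplication by $|\lambda|^\gamma$, gives
$$\|w\|_{L^2X}+\big\||\lambda|^\gamma\hat w\big\|_{L^2X_0}\le C(K)\|L_0w\|_{L^2H}.\tag{4.3}$$
By density and Friedrichs' mollifier lemma, (4.3) holds whenever $w\in L^2X$ and $L_0w\in L^2H$. Thus $L_0$ is invertible and $\|GL_0^{-1}\|\le C\mu^{-\gamma}$. A second Neumann series inverts $L$.

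(ii) If $a(x)\ge0$, then $R(x,\lambda)$ is bounded and holomorphic in $\operatorname{Re}\lambda\ge\mu$. By the Paley–Wiener theorem, $\operatorname{Op}(R)f$ vanishes on $(x_*-\eta,x_*)$. Let $\Pi$ be multiplication by $\mathbf 1_{x\ge x_*}$. Cutting off by $\Pi$ therefore creates no jump, and
$$L_0\Pi\operatorname{Op}(R)f=f-\Pi\operatorname{Op}\big((1+DR)B_xR\big)f .$$
A Neumann series in $\Pi L^2H$ gives a solution of $L_0w=f$ supported in $x\ge x_*$. By uniqueness, $L_0^{-1}$ preserves this support condition. So does $L^{-1}$.

(iii) Suppose $w\in H^\sigma X_0$ for some $0\le\sigma\le s$. Let $M_N$ be the Fourier multiplier with symbol $m_N=\min(\langle\xi\rangle,N)^\sigma$. Separating the cases $|\xi-\eta|\le\langle\eta\rangle/2$ and $|\xi-\eta|>\langle\eta\rangle/2$ gives
$$|m_N(\xi)-m_N(\eta)|\,\langle\eta\rangle^{1-\sigma}\le C\big(\langle\xi-\eta\rangle+\langle\xi-\eta\rangle^s\langle\eta\rangle^{1-s}\big).$$
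Young's inequality yields, uniformly in $N$,
$$\|(BM_N-M_NB)(\partial_x+\mu)w\|_{L^2H}+\|M_NGw\|_{L^2H}\le C\|w\|_{H^\sigma X_0}.$$
Apply (4.3) to $M_Nw$ and let $N\to\infty$. We obtain
$$\|w\|_{H^\sigma X}+\|w\|_{H^{\sigma+\gamma}X_0}\le C\big(\|f\|_{H^sH}+\|w\|_{H^\sigma X_0}\big).$$
Starting from (i), finitely many steps reach $\sigma=s$. ∎

## 5. Proof of Theorem 1

### Reduction

Fix $\zeta\in C_c^\infty([0,\infty))$ equal to $y^2/2$ near $0$. The boundary conditions in (1.2) amount to writing
$$\tau=\bar\tau+t,\qquad r=\bar r+\rho,\qquad\Psi=\bar\Psi+\phi+(r^2\tau-\bar r^2\bar\tau)\zeta,\qquad w=(\phi,\rho)\in X.$$
The equation becomes
$$\mathbf B(x,w,t)w_x-Dw+\mathbf g(x,w,t,t_x)=0.\tag{5.1}$$
Here $\mathbf B$ is the operator of Section 3 associated with
$$U=r\Psi',\qquad h=1-\Psi'^2+2r\tau[U,\zeta],$$
and
$$\mathbf g=\Big[U,\ \bar\Psi_x+\big(2r\bar r_x\tau+r^2\tau_x-(\bar r^2\bar\tau)_x\big)\zeta\Big]+\bar r_x(1-\Psi'^2)-\bar\Psi'''-(r^2\tau-\bar r^2\bar\tau)\zeta'''.$$

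The maps $\mathbf B$ and $\mathbf g$ are continuous polynomials in $(w,t,t_x)\in X_0\times\mathbb R^2$, with values in $\mathcal L(X_0,H)$ and $H$. Their coefficients are smooth in $x$. The same holds with $X_0,H$ replaced by $X,\mathcal H^1$. Since the reference layer is a solution,
$$\mathbf g=G_0(x)w+\mathbf n(x,w,t,t_x),$$
where every term of $\mathbf n$ contains $t$ or $t_x$, or is at least quadratic in $w$.

### Admissibility

We claim that if $w,t$ are real and $\beta=|t|+|\rho|+\|\phi'\|_{\mathcal H^3}$ is small, then $(U,h)$ is $K$-admissible for a fixed $K$, with $a\ge-C\beta$.

Only the two-sided bound on $[0,1]$ needs proof. Put $V=U/y$ and $\bar V=\bar r\bar\Psi'/y$. Then $\|V-\bar V\|_{C^1[0,1]}\le C\beta$, and $\bar V\ge c_1y$ by (1.3). Choose $y_1\le1$ so that $\bar V'$ oscillates by at most $c_1/4$ on $[0,y_1]$.

- If $\bar V(0)>c_1y_1/4$, then $V\asymp1$ on $[0,1]$. Take $a=1$.
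- Otherwise $\bar V'\ge c_1/2$ on $[0,y_1]$, so $V'\asymp1$ there. Take $a=V(0)$ if $V(0)\ge0$. If $V(0)<0$, let $-a=O(\beta)$ be the zero of $V$.

This proves the claim.

Choose a smooth map $\kappa:\mathbb R\to J$ equal to $x$ near $[x_0,x_1]$ and to $x_0$ for large $|x|$. Evaluate all the coefficients of the polynomials above at $\kappa(x)$. Let $\theta\in C_c^\infty(\mathbb R)$ equal one near $[x_0,x_1]$.

Enlarge $K$ so that, whenever $\|\theta w\|_{C^nX_0}+\|t\|_{C^n}\le1$, it bounds the $C^n$ norm of $\mathbf B(x,\theta w,t)$ together with the zeroth-order coefficients used below. Now fix $\mu=\mu(K)$. All later smallness conditions may depend on $\mu$.

### Existence

By Seeley's extension theorem [S], extend $t$ to a smooth function on $\mathbb R$ with comparable $C^{n+3}$ norm, supported in a fixed compact subset of $[x_0,\infty)$. Put $s=n+2$ and $\delta=C_1\|t\|_{C^{s+1}}$.

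Let $\mathcal S$ be the set of real $v=(\phi_v,\rho_v)\in H^sX$ that vanish for $x\le x_0$ and satisfy
$$\|v\|_{H^sX}\le\delta,\qquad\|\phi_v''''\|_{L^\infty H}\le\sqrt\delta .$$
It is closed in $L^2X$ by weak compactness. For $v\in\mathcal S$ put $w=\theta e^{\mu x}v$, and define $v^+$ by
$$\mathbf B(x,w,t)(\partial_x+\mu)v^+-Dv^++\theta G_0v^+=-e^{-\mu x}\mathbf n(x,w,t,t_x).\tag{5.2}$$

For small $\delta$, the coefficients are admissible with $a\ge-1/\mu$, so Proposition 7 applies. They have $a\ge0$ for $x\le x_0$, so $v^+$ vanishes there by (ii). Part (iii) gives
$$\|v^+\|_{H^sX}\le C(\|t\|_{C^{s+1}}+\delta^2)\le\delta$$
if $C_1$ is large and $t$ is small. Solving (5.2) for $Dv^+$ and using the polynomial bounds in $\mathcal H^1$, we also get
$$\|Dv^+\|_{C^n\mathcal H^1}\le C\delta.\tag{5.3}$$
Hence $v^+\in\mathcal S$. Subtracting two copies of (5.2) and applying (i) gives
$$\|v_1^+-v_2^+\|_{L^2X}\le C\delta\|v_1-v_2\|_{L^2X_0}.$$
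There is therefore a fixed point. The corresponding $w$ solves (5.1) on $I$, and (5.3) gives the required closeness. The assertion about the sign of $u$ follows from admissibility.

### Smoothness

Suppose $v\in H^\sigma X_0$ with $\sigma\ge s$. The source in (5.2) and the nonconstant parts of its coefficients then have finite $|\cdot|_\sigma$ norms. By (iii), $v\in H^\sigma X\cap H^{\sigma+\gamma}X_0$. This step needs no further smallness, so $v\in C^\infty(\mathbb R;X)$.

If $1-\Psi'\in C^\infty(I;\mathcal H^k)$ with $k\ge2$, then (1.2) gives $\Psi'''\in C^\infty(I;\mathcal H^{k-1})$. Hence $1-\Psi'\in C^\infty(I;\mathcal H^{k+1})$. Induction completes the proof of (a).

### Stability and uniqueness

Let $(w_i,t_i)$ represent two $\varepsilon$-close layers, and put $v=e^{-\mu x}(w_1-w_2)$. Apply the mean value formula to $\mathbf B(x,\cdot,\cdot)\partial_xw_2+\mathbf g$. For $x\le x_1$ we obtain
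$$\mathbf B(x,w_1,t_1)(\partial_x+\mu)v-Dv+Gv=f,\qquad\|f\|_{L^2H}\le C\|t_1-t_2\|_{H^1(I)}.$$
The coefficient $G$ is bounded independently of $\mu$. Extend $w_1,t_1$ beyond $x_1$ with comparable norms, and extend $G,f$ by zero. For small $\varepsilon$, Proposition 7 applies to the resulting operator $L$.

Take $x_*<x_1$ so close to $x_1$ that $\tau_1\ge0$ near $x_*$. Let $\theta_*$ be a cutoff equal to one for $x\le x_*$ and to zero near and beyond $x_1$. Then
$$L(\theta_*v)=\theta_*f+(\partial_x\theta_*)\mathbf Bv .$$
By (ii), the last term does not affect the solution on $x<x_*$. By (i), $\|v\|_{L^2((-\infty,x_*);X)}\le C\|f\|_{L^2H}$. Letting $x_*\uparrow x_1$ proves (b). ∎

## 6. Proofs of Theorems 2 and 3

We need the Falkner–Skan profiles near zero wall shear. Their existence is classical (see [Ha, Ch. XIV]). We include a shooting proof because we need uniform bounds.

**Lemma 8.** There are $\alpha_0,k_0,k_1>0$ such that, for each $\alpha\in[0,\alpha_0]$ and some $k\in[k_0,k_1]$, the solution of
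$$f'''+ff''=1-kf'^2,\qquad(f,f',f'')(0)=(0,0,\alpha),$$
is global and satisfies, uniformly in $\alpha$,
$$f'(z)\ge c\min(z^2,1),\qquad|\partial_z^j(f'-k^{-1/2})|\le C_je^{-cz^2}\quad(j\ge0).$$

*Proof.* Put $g=1-kf'^2$. As long as $g>0$, the equation gives $f,f',f''>0$ for $z>0$, and $f'''\le1$. So either $g$ reaches zero transversally, or the solution is global with $g>0$. Call $(k,\alpha)$ *overshooting* in the first case. This is an open condition.

For $\alpha=0$, the scaling $f=k^{-3/4}F(k^{1/4}z)$ leads, as $k\to\infty$, to $F'''=1-F'^2$. Its solution crosses $F'=1$. Hence some $k_1$ overshoots for all small $\alpha$.

While $g>0$, the ratio $R=g/f''$ satisfies
$$R'=R(f-R)-2kf',\qquad kf'\le\sqrt k .$$
Consider the following open condition:

$(*)$ At some point before $g$ vanishes, $R>1$ and $f>1+2\sqrt k$.

It implies $R>1$ from that point on, and so excludes overshooting. It holds for $k=\alpha=0$, where $R'=R(f-R)$ and $f\to\infty$. Hence it holds for all $k\le k_0$ and $\alpha\le\alpha_0$, if $k_0,\alpha_0$ are small.

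Let $k\in[k_0,k_1]$ be the infimum of the overshooting values. By openness, it neither overshoots nor satisfies $(*)$. Since $f'''(0)=1$ and $f''>0$, the lower bound on $f'$ holds uniformly. Thus $f\ge cz$ for $z\ge1$. Beyond a fixed point we then have $R\le1$, so $0<g\le f''$ and $f'''/f''=R-f\le1-cz$. This gives Gaussian decay of $f''$ and $g$. The equation gives the higher derivatives. ∎

Put $\nu=1/(2+k)$. Direct substitution shows that $\bar\psi=x^\nu f(\nu x^{\nu-1}y)$ solves (1.1) for $x>0$, with
$$\bar u_E=\nu k^{-1/2}x^{2\nu-1},\qquad\bar p_x=\nu^3x^{4\nu-3}>0,\qquad\bar\tau=\alpha\nu^2x^{3\nu-2}.$$
By Lemma 8, Theorem 1 applies to these layers on each compact $J\subset(0,\infty)$, with constants independent of $\alpha$. Since $p_x=r_x/r^3$, all sufficiently close layers satisfy $p_x\ge c>0$, again uniformly in $\alpha$.

*Proof of Theorem 2.* Take $J=[1/2,5]$, $x_0=1$ and $x_1=4$. Fix a smooth function $\omega$ that equals one for $x\le1$ and whose only zeros are simple zeros at $2$ and $3$. Prescribe $\tau=\omega\bar\tau$. Since $\|\tau-\bar\tau\|_{C^{n+3}}\le C\alpha$, Theorem 1 applies for small $\alpha>0$. Extend the solution to $0<x\le1/2$ by $\bar\psi$. This gives assertions 1 and 2.

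At the wall, $\psi_{yyy}=p_x\ge c$. By closeness, $\psi_{yyy}\ge c/2$ on a strip $[1,4]\times[0,y_2]$ independent of $\alpha$. For small $\alpha$, we have $u>0$ above this strip. Inside it, the smooth function
$$\psi/y^2=\int_0^1(1-s)\psi_{yy}(x,sy)\,ds$$
has $y$-derivative at least $c/12$, and its value at the wall is $\tau/2=O(\alpha)$. The implicit function theorem gives the curve $\Gamma$, with $\Gamma_x=-3\tau_x/p_x\ne0$ at $x=2$ and $x=3$. The negative level sets of $\psi$ are compact subsets of the bubble. By Sard's theorem, almost all of them consist of closed streamlines. ∎

*Proof of Theorem 3.* Translate the interval into $(1,\infty)$, and extend the given function $\tau$ smoothly so that it vanishes for $x\le1$. Take the reference layer with $\alpha=0$, for which $\bar\tau\equiv0$. For large $N$, Theorem 1 gives a smooth layer with wall shear $N^{-3}\tau$ and $p_x>0$. The symmetry
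$$\psi(x,y)\mapsto N\psi(x,Ny),\qquad u_E\mapsto N^2u_E,\qquad p\mapsto N^4p$$
preserves (1.1) and multiplies the wall shear by $N^3$. ∎
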